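# The number of hypertrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** The higher-dimensional matrix-tree theorems count spanning trees weighted by the squared order of their torsion. We determine the unweighted count to exponential order. Over every field, the number of $d$-dimensional hypertrees on $n$ vertices is $((\gamma_{d+1}+o(1))n)^{\binom{n-1}{d}}$, where $\gamma_k=\min_{x>0}e^{x/k}(1-e^{-x})/x$. The same constants count the spanning trees of cubes and of all regular polytopal complexes of large degree. We also find the local limit of a uniform spanning tree, prove the Linial–Peled conjecture that almost no hypertree is collapsible, and show that the top-homology threshold of the Linial–Meshulam complex is the same over every field.

## 1. Introduction

### 1.1 Previous results

Fix $d\ge2$. A *$d$-hypertree* over a field $\mathbb F$ is a $d$-dimensional simplicial complex $T$ on $[n]$ with full $(d-1)$-skeleton and $H_d(T;\mathbb F)=H_{d-1}(T;\mathbb F)=0$. Equivalently, its $d$-faces form a column basis of the boundary matrix $\partial_d$ of the simplex. Let $\mathcal T_{n,d}(\mathbb F)$ be the set of these complexes, and put $\mathcal T_{n,d}=\mathcal T_{n,d}(\mathbb Q)$.

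The problem of counting higher-dimensional trees goes back to Bolker [Bo]. Kalai [Ka] proved that
$$\sum_{T\in\mathcal T_{n,d}}|H_{d-1}(T;\mathbb Z)|^2=n^{\binom{n-2}{d}}.$$
Adin [Ad] found the analogous formula for complete colorful complexes. Duval, Klivans and Martin [DKM] proved a matrix-tree theorem for cell complexes and found the formula for cubes. All these counts carry the torsion weight.

For the number of trees itself, Kalai showed that
$$\Big(\frac{n}{d+1}\Big)^{\binom{n-1}d}\le|\mathcal T_{n,d}|\le\Big(\frac{en}{d+1}\Big)^{\binom{n-1}d}.$$
Linial and Peled [LP2] improved both bounds. For $d=2$ their lower constant is about $0.751$, and their upper constant is slightly below $e/3\approx0.906$.

The torsion-weighted, or *determinantal*, measure is now well understood. Its local limit was found by Mészáros [M1] and by Nachmias and Peled [NP]. Its torsion growth and entropy were found by Mészáros [M2] and by Mészáros and Peled [MP]; the entropy gives another lower bound on the number of trees. To my knowledge, even the existence of a growth constant for the unweighted count was open.

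### 1.2 New results

For $k\ge3$ define
$$\gamma_k=\min_{x>0}\ \frac{1-e^{-x}}{x}\,e^{x/k},$$
and let $a=a_k$ be the minimizer. For example, $\gamma_3\approx0.841$ and $\gamma_4\approx0.665$.

**Theorem 1.** For every $d\ge2$ and every field $\mathbb F$,
$$|\mathcal T_{n,d}(\mathbb F)|=\big((\gamma_{d+1}+o(1))\,n\big)^{\binom{n-1}{d}}.$$
The upper bound $|\mathcal T_{n,d}(\mathbb F)|\le(\gamma_{d+1}n)^{\binom{n-1}d}$ holds for all $n>d$.

This is a case of a general theorem. Fix $k\ge3$. Call a sequence of matrices $A$, over arbitrary fields, *regular* if:

- **(R1)** every column has exactly $k$ nonzero entries;
- **(R2)** every row has exactly $D$ nonzero entries, where $D\to\infty$;
- **(R3)** any two rows are both nonzero in at most one column.

This is the setting of [NP, MP], except that we allow any field and any nonzero entries. We call the rows *points* and the columns *lines*, and identify a line with its support. Write $V$ for the set of points and $E$ for the set of lines, and put
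$$N=|V|,\qquad M=|E|=ND/k,\qquad r=\operatorname{rank}A.$$
Let $Y_c\subseteq E$ contain each line independently with probability $p=(c+o(1))/D$.

Put $\beta=\beta(c)=c/(e^c-1)$. Let $\mathbb T_c$ be the following branching tree of points and lines. Points have type I or II, and the root has type I.

- Each point of type I has a $\mathrm{Poisson}(c)$ number of child lines, conditioned to be positive. Each of these lines has $k-1$ new points of type I.
- Each point of either type has $\mathrm{Poisson}((k-1)\beta)$ further child lines. Each of these has one new point of type II and $k-2$ of type I.

Sets $G\subseteq E$ *converge locally* to $\mathbb T_c$ if, for every fixed radius, the empirical distribution of the balls around points in the incidence graph of $(V,G)$ converges to the law of the ball around the root of $\mathbb T_c$.

**Theorem 2.** For every regular sequence of matrices:

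**(a)** The number of column bases of $A$ is $((\gamma_k+o(1))D)^N$.

**(b)** A uniformly random column basis converges locally, in probability, to $\mathbb T_a$.

**(c)** For fixed $c>0$,
$$\frac1N\log\mathbb P(Y_c\text{ has rank }r)\longrightarrow\begin{cases}\log(\gamma_kc)-c/k,&c\le a,\\ \log(1-e^{-c}),&c\ge a.\end{cases}$$

For the cube $Q_n$, the matrix $\partial_d$ has $k=2d$ and $D=n-d+1$. So the number of cellular spanning $d$-trees of $Q_n$, in the sense of [DKM], is
$$\big((\gamma_{2d}+o(1))\,n\big)^{\binom n{d-1}2^{n-d+1}}.$$
Likewise, the complete colorful complex with $d+1$ classes of size $n$ has $((\gamma_{d+1}+o(1))n)^{(d+1)n^d}$ spanning trees. Part (a) is the higher-dimensional analogue of Alon's theorem on regular graphs [Al]. Part (b) answers, for the uniform measure, a question raised in [LP1].

A hypertree is *$d$-collapsible* if all its $d$-faces can be removed by repeatedly deleting a $(d-1)$-face that lies in exactly one $d$-face, together with that $d$-face. Let $\mathcal C_{n,d}$ be the set of such hypertrees. Linial and Peled conjectured that $|\mathcal C_{n,d}|/|\mathcal T_{n,d}|\to0$ [LP2, Conjecture 1.3], and asked whether the following stronger statement holds.

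**Theorem 3.** For every $d\ge2$, we have $|\mathcal C_{n,d}|/|\mathcal T_{n,d}|=e^{-\Omega(n^d)}$.

Finally, let $Y_d(n,p)$ be the Linial–Meshulam complex, and put $c_d^*=a/(1-e^{-a})^d$ with $a=a_{d+1}$. Aronshtam and Linial [AL] and Linial and Peled [LP1] showed that $c_d^*/n$ is the threshold for top homology in characteristic zero. It was conjectured in [LP1] that the threshold does not depend on the coefficients.

**Theorem 4.** Fix a field $\mathbb F$ and $c>0$, and let $Y=Y_d(n,c/n)$. With high probability,
$$\dim H_d(Y;\mathbb F)=\dim H_d(Y;\mathbb Q)+o(n^d).$$
If $c<c_d^*$, then with high probability $H_d(Y;\mathbb F)$ is generated by boundaries of $(d+1)$-simplices. Thus the threshold is $c_d^*/n$ over every field.

### 1.3 Outline and notation

For $F\subseteq E$, let $\operatorname{rk}F$ be the rank of the columns $A_e$, $e\in F$. Let $\nu(F)$ be the maximum size of a matching between points and incident lines of $F$. Expanding a nonzero minor shows that $\operatorname{rk}F\le\nu(F)$.

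In Section 2, this inequality and the van den Berg–Kesten inequality give the upper bound. Section 3 shows that $\operatorname{rk}=\nu-o(N)$ outside an event of superexponentially small probability. Section 4 constructs enough sets with $\nu=N-o(N)$ to meet the upper bound. Sections 5–7 deduce the theorems.

Write $\gamma=\gamma_k$. For $|G|=O(N)$ we have
$$\mathbb P(Y_c=G)=(c/D)^{|G|}e^{-cN/k+o(N)}.\tag{1}$$

The function defining $\gamma$ equals $\int_0^1e^{x(1/k-u)}\,du$. Its logarithm is strictly convex, has derivative $1/k-1/2<0$ at $0$, and tends to infinity. So $a$ exists and is unique. The logarithmic derivative is $(x/k+\beta(x)-1)/x$. We claim that for $c\ge a$,
$$a/k+\beta(a)=1,\qquad c/k+\beta(c)\ge1,\qquad (k-1)\beta(c)<1.\tag{2}$$
The first two statements follow from convexity. As $\beta$ is decreasing, it suffices to check the third at $c=a$. There $\beta\cdot(a+\beta)=\big(a/(2\sinh(a/2))\big)^2<1$, so $a\beta<1-\beta^2$. Substituting $a=k(1-\beta)$ gives $k\beta<1+\beta$.

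## 2. The upper bound

We use the van den Berg–Kesten inequality [BK]: under a product measure, the probability that several increasing events occur with pairwise disjoint witnesses is at most the product of their probabilities.

**Lemma 5.** Let $F\subseteq E$ and $m=|F|$. If $Y$ contains each line independently with probability $p\in(0,1)$, then
$$\mathbb P\big(\operatorname{rk}(F\cup Y)=r\big)\le\big(1-(1-p)^D\big)^{r-km}.\tag{3}$$
Consequently, with $\Lambda=DN/r$ and $C=a(1-e^{-a})^{-k}$,
$$\#\{\text{bases containing }F\}\le(\gamma\Lambda)^r(C/\Lambda)^m.\tag{4}$$

*Proof.* Fix a set $V_0$ of $r$ linearly independent rows. If $F\cup Y$ contains a column basis $B$, then the $V_0\times B$ submatrix is nonsingular. Hence $V_0$ can be matched into $B$.

At least $r-km$ points of $V_0$ lie on no line of $F$, and these points are matched to distinct lines of $Y$. For these points $v$, the events "$Y$ contains a line through $v$" therefore occur disjointly. This proves (3).

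Now take $1-p=e^{-a/\Lambda}$. Since $\Lambda\ge D$, the right side of (3) can be replaced by $(1-e^{-a})^{r-km}$; this is trivial if the exponent is negative. Since $M/\Lambda=r/k$, every basis $B\supseteq F$ satisfies
$$\mathbb P(Y=B\setminus F)=(e^{a/\Lambda}-1)^{r-m}e^{-ar/k}\ge(a/\Lambda)^{r-m}e^{-ar/k}.$$
Dividing gives (4). ∎

For the simplex we have $k=d+1$, $N=\binom nd$, $D=n-d$ and $r=\binom{n-1}d$. So $\Lambda=n$, and $F=\emptyset$ gives the upper bound in Theorem 1.

## 3. Rank and matching number

**Proposition 6.** For fixed $c,\varepsilon>0$,
$$\mathbb P\big(\nu(Y_c)-\operatorname{rk}Y_c>\varepsilon N\big)=e^{-\omega(N)}.$$

We will replace the columns, one at a time, by generic columns with the same supports. To control the replacements we first add a few random coordinate vectors. This device is called pinning. It comes from Montanari [Mo] and was applied to the rank of configuration-model matrices in [CEGHR]. The sampling estimate (5) below is familiar from locally decodable codes [KT].

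Let $\mathbb K$ be an extension of the field of $A$, and let $\mathbf 1_v$ denote the coordinate vectors of $\mathbb K^V$. For a subspace $W$ and a set $P\subseteq V$, put $W[P]=W+\langle\mathbf 1_v:v\in P\rangle$. Set
$$L=\lfloor D^{1/(2k-1)}\rfloor,\qquad h=L^{-2},$$
so that $h^{-(k-1)}\le D/L$. An *$h$-random* set contains each point independently with probability $h$.

Suppose that $x\ge1$ lines $e$ through $v$ satisfy $A_e\in W$. If $P\supseteq e\setminus\{v\}$ for one of them, then $\mathbf 1_v\in W[P]$. The sets $e\setminus\{v\}$ are disjoint by (R3). So for $h$-random $P$,
$$\mathbb P(\mathbf 1_v\notin W[P])\le(1-h^{k-1})^x\le\frac{D}{Lx}.\tag{5}$$

Call a line $e$ *accidental* for $W$ if $A_e\in W$ but $\mathbf 1_v\notin W$ for some $v\in e$.

**Lemma 7.** There is a random set $P\subseteq V$ with $\mathbb E|P|\le N/L$ such that, for every fixed subspace $W$, the expected number of accidental lines for $W[P]$ is at most $2kM/L$.

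*Proof.* Let $P_1,\dots,P_L$ be independent $h$-random sets, and put $W_i=W[P_1\cup\dots\cup P_i]$. Fix a point $v$. If $\mathbf 1_v\notin W_i$, let $X_i$ be the number of lines $e\ni v$ with $A_e\in W_i$. Otherwise let $X_i=0$. Applying (5) conditionally on $W_i$ gives
$$\mathbb EX_i\le D\,\mathbb P(\mathbf 1_v\in W_{i+1}\setminus W_i)+D/L.$$
The events on the right are disjoint for different $i$, so $\sum_{i=0}^{L-1}\mathbb EX_i\le2D$.

Take $P=P_1\cup\dots\cup P_I$, with $I$ independent and uniform in $\{0,\dots,L-1\}$. Then $\mathbb E|P|\le LhN=N/L$. Summing over $v$ bounds the expected number of accidental lines by $2ND/L=2kM/L$. ∎

*Proof of Proposition 6.* Suppose the probability is at least $e^{-O(N)}$ along a subsequence. By Chernoff's bound and the pigeonhole principle, there is $m=O(N)$ such that the family $\mathcal F$ of $m$-sets with $\nu-\operatorname{rk}>\varepsilon N$ satisfies $|\mathcal F|p^m\ge e^{-O(N)}$. Necessarily $m>\varepsilon N$. Since $m!\ge(Mp)^me^{-Mp}$, we get
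$$m!\,|\mathcal F|\ge M^me^{-O(N)}.$$

Let $(e_1,\dots,e_m)$ be a uniform member of $\mathcal F$, listed in uniformly random order. With $\operatorname{Ent}$ denoting Shannon entropy, put
$$\delta_j=\log M-\operatorname{Ent}(e_j\mid e_1,\dots,e_{j-1}).$$
These numbers are nonnegative and sum to $O(N)$. They are nondecreasing by exchangeability. Hence $\delta_\ell=O(1)$ for $\ell=m-\lfloor\varepsilon N/2\rfloor$.

Let $\mathbb K$ be obtained by adjoining independent indeterminates $x_{v,e}$, and put $g_e=\sum_{v\in e}x_{v,e}\mathbf 1_v$. Distinct matchings give distinct monomials in a minor, so the rank of $(g_e)_{e\in F}$ is exactly $\nu(F)$. Take $P$ from Lemma 7, independently of the $e_j$, and define
$$\rho_i=\dim\,\langle g_{e_1},\dots,g_{e_i},A_{e_{i+1}},\dots,A_{e_\ell}\rangle[P].$$
Discarding the last $m-\ell$ lines lowers $\nu$ by at most $\varepsilon N/2$. Therefore
$$\rho_\ell-\rho_0\ge\varepsilon N/2-|P|.\tag{6}$$

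Let $U_i$ be the span of the $g_{e_j}$ with $j<i$ and the $A_{e_j}$ with $i<j\le\ell$. We have $\rho_i-\rho_{i-1}\le1$. Equality forces $A_{e_i}\in U_i[P]$ and $g_{e_i}\notin U_i[P]$, so it implies the event
$$\mathcal E_i=\{e_i\text{ is accidental for }U_i[P]\}.$$

Compare the law $\mathbb P$ of $(P,e_1,\dots,e_\ell)$ with the law $\mathbb P'$ in which $e_i$ is replaced by an independent uniform line. The space $U_i$ is determined by the other lines, so Lemma 7 gives $\mathbb P'(\mathcal E_i)\le2k/L$. By exchangeability, the relative entropy $\mathrm{KL}(\mathbb P\,\|\,\mathbb P')$ equals $\delta_\ell$. The standard inequality
$$\mathbb P(\mathcal E)\log\frac1{\mathbb P'(\mathcal E)}\le\mathrm{KL}(\mathbb P\,\|\,\mathbb P')+\log2$$
now gives $\mathbb P(\mathcal E_i)=O(1/\log L)$. Thus $\mathbb E(\rho_\ell-\rho_0)\le o(N)$, contradicting (6). ∎

We also need to complete sets of almost full rank.

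**Lemma 8.** We have $N-r=o(N/\log D)$. If $G\subseteq E$ and $j=r-\operatorname{rk}G=o(N)$, then at least $D^je^{-o(N)}$ sets $J$ of size $j$ satisfy $\operatorname{rk}(G\cup J)=r$.

*Proof.* Put $s=\lceil3N/L\rceil$. Since $N>D$, we have $s\log D=o(N)$.

Given a subspace $W$, let $U$ be the set of points lying on more than $D/2$ lines with $A_e\notin W$. For every $P$,
$$\operatorname{codim}W\le|P|+\#\{v:\mathbf 1_v\notin W[P]\}.$$
Take $P$ to be $h$-random and apply (5) to the points outside $U$. Taking expectations gives $\operatorname{codim}W\le|U|+s$. So at least $(\operatorname{codim}W-s)D/(2k)$ columns lie outside $W$. Applied to the column space, this gives $N-r\le s$.

If $j\le s$, one completion suffices. Otherwise, add $j-s$ lines one at a time, each increasing the rank. There are at least $(j-s)!\,(D/2k)^{j-s}$ ordered choices, hence at least $(D/2k)^{j-s}$ unordered ones. Complete each arbitrarily with $s$ more lines. Any $J$ arises at most $2^j$ times, which proves the bound. ∎

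## 4. Many sets with an almost perfect matching

**Proposition 9.** Fix $c\ge a$. There are families $\mathcal G$ of subsets of $E$ with
$$\mathbb P(Y_c\in\mathcal G)\ge(1-e^{-c})^Ne^{-o(N)}$$
such that, uniformly over $G\in\mathcal G$, we have $|G|=(c/k+\beta+o(1))N$ and $\nu(G)=N-o(N)$, and $G$ converges locally to $\mathbb T_c$.

*Proof.* We construct a random set $G$ with these properties and compare its law with that of $Y_c$.

**The construction.** Give the points independent *values* $\xi_v$ with law
$$\pi_0=\beta,\qquad\pi_1=0,\qquad\pi_j=\frac{c^j}{j!\,(e^c-1)}\quad(j\ge2).$$
This is a positive Poisson variable with the value $1$ replaced by $0$. Its mean is $c$. Let $Z=\{v:\xi_v=0\}$.

Give each point $v$ a set of $\xi_v$ *slots*. A *lift* of a line is a choice of one slot at each of its points. Each lift has an independent exponential clock of rate $1/(Dc^{k-1})$. When a clock rings, we accept the lift if all its slots are free, and those slots become occupied. We stop at time $t$. Let $K$ be the multiset of lines underlying the accepted lifts.

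Independently, each $v\in Z$ *chooses* a uniform line $f(v)$ through $v$. Let $G$ be the set of lines that lie in $K$ or are chosen.

**Step 1: local analysis for fixed $t$.** We follow Spencer's branching-process analysis of greedy packing [Sp]. Call the choices $f(v)$ and the lifts ringing by time $t$ *arrivals*. Given $\xi$, the clocks and choices are independent. The expected number of arrivals on a line $e$ is at most
$$D^{-1}\Big(k+tc^{1-k}\prod_{u\in e}\xi_u\Big).$$

By (R3), the $D$ tuples $(\xi_u)_{u\in e\setminus\{v\}}$, for $e\ni v$, are independent. So with probability $1-o(1)$ the point $v$ is *typical*: these tuples have empirical law $\pi^{\otimes(k-1)}+o(1)$, and their products have average $c^{k-1}+o(1)$.

Explore the arrivals to a bounded depth from boundedly many distinct starting points. There are $O(D^\ell)$ possible paths of $\ell$ lines. Each arrival on a path contributes a factor $D^{-1}$ times a polynomial in the values, and $\pi$ has all moments. So the explored region has bounded expected size. By Cauchy–Schwarz, it contains an atypical point with probability $o(1)$. By (R3), only $O(1)$ lines pass through two points of a bounded explored set. Hence with high probability the region is a disjoint union of trees, one for each starting point.

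Poisson approximation at typical points shows that these trees converge jointly to independent copies of the following structure.

- The starting point has a value with law $\pi$.
- New lifts through each slot ring as a rate-one Poisson process on $[0,t]$. Their other points have independent values with the size-biased law $j\pi_j/c$.
- Each point lies on $\mathrm{Poisson}((k-1)\beta)$ new lines chosen by other points. Each point of value $0$ also lies on its own chosen line. On a chosen line, the new points other than the chooser have independent values with law $\pi$.

Whether a lift is accepted depends only on chains of lifts with decreasing times in which consecutive lifts share a slot. In the limit, the expected number of such chains of length $\ell$ is at most $(kt)^\ell/\ell!$. So acceptance is determined by a bounded neighborhood, up to arbitrarily small probability, and it passes to the limit. In the limit it is independent of the values of the points involved, and different slots of one point behave independently.

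Let $q(s)$ be the limiting probability that a slot is free at time $s$. The slot is free exactly when no lift through it has rung while its other $k-1$ slots were free in their own subtrees. Therefore
$$q(s)=\exp\Big(-\int_0^sq(u)^{k-1}du\Big),\qquad\text{so}\qquad q(s)=(1+(k-1)s)^{-1/(k-1)}.$$

Starting from two random points, or from the points of two random lines, gives laws of large numbers for local statistics. The moments of $\pi$ supply uniform integrability. In particular, at time $s$ there are $(cq(s)+o(1))N$ free slots. There are also $(c^kq(s)^k+o(1))M$ *available* lifts, meaning lifts with all slots free. By monotonicity, these estimates hold uniformly on $[0,t]$ with high probability.

Put $m_0=cN/k$ and $m=|K|$. Eliminating $q(s)$, we find that with high probability, uniformly for $i\le m$, the number of available lifts after $i$ acceptances is
$$(1+o(1))\,Mc^k(1-i/m_0)^k.\tag{7}$$

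**Step 2: the limit.** Now let $t\to\infty$ sufficiently slowly with $D$. Then (7) still holds. Since $q(t)\to0$, we also have $m_0-o(N)\le m\le m_0$ with high probability. The triple $(\xi,K,f)$ converges locally to a marked tree $\mathbb S$. In $\mathbb S$, every slot carries exactly one line of $K$, whose new points have independent size-biased values, and the chosen lines are as in Step 1.

The limit is a tree and the degrees have bounded second moments. So there are only $o(N)$ repetitions among the lines of $K$ and the chosen lines. Hence $|G|=(c/k+\beta+o(1))N$.

Forgetting the marks turns $\mathbb S$ into $\mathbb T_c$. To see this, give a point type II if it is reached through the line it chose, and type I otherwise. At a point of type I, count the child lines that belong to $K$ or are chosen by that point. This count is $\max(\xi,1)$ if its value has law $\pi$. It is $\xi-1$ if the point was reached through $K$, in which case $\xi$ is size-biased. In both cases the count is $\mathrm{Poisson}(c)$ conditioned to be positive.

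**Step 3: the matching.** We use the following case of a theorem of Bordenave, Lelarge and Salez [BLS, Theorem 3]. Suppose that bipartite incidence graphs converge locally to the unimodular Galton–Watson tree whose lines have degree $k$ and whose point degrees have generating function $\phi$ and mean $c$. Then the proportion of points missed by a maximum matching tends to $\max_{[0,1]}\Phi$, where
$$\Phi(x)=\phi(1-x^{k-1})-\frac ck\big(1-kx^{k-1}+(k-1)x^k\big).$$

This applies to $K$, with $\phi(z)=\beta+(e^{cz}-1-cz)/(e^c-1)$. We have $\Phi(0)=1-c/k$ and $\Phi(1)=\beta$, and
$$\Phi'(x)=c(k-1)x^{k-2}u(x),\qquad u(x)=\frac{1-e^{-cx^{k-1}}}{1-e^{-c}}-x.$$
Here $u(0)=u(1)=0$ and $u'(0)=-1$. On $(0,1)$, the function $u''$ has the sign of $k-2-c(k-1)x^{k-1}$, so it vanishes at most once. By Rolle's theorem, $u$ has at most one zero in $(0,1)$. Since $u$ is negative just to the right of $0$, the function $\Phi$ has no interior maximum. By (2), $\max\Phi=\beta$.

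Thus $K$ matches all but $o(N)$ points of $V\setminus Z$. The chosen lines match all but $o(N)$ points of $Z$, using lines outside $K$. So $\nu(G)=N-o(N)$ with high probability.

**Step 4: $G$ almost determines $(\xi,K,f)$.** Consider *peeling*: in each round, delete every line containing a point of degree one, and record that point as its chooser.

In $\mathbb S$, a line is only ever deleted by its true chooser. Indeed, suppose this has held in all earlier rounds, and let $v$ have degree one. No line of $K$ has been deleted, and $\pi_1=0$, so $v\in Z$. The line $f(v)$ has not been deleted, since otherwise $v$ would have degree zero. So the remaining line at $v$ is $f(v)$.

Conversely, every chosen line $f(v)$ is eventually deleted. Consider the other points whose chosen lines contain $v$, then the points whose chosen lines contain those, and so on. This family grows as a branching process with mean offspring $(k-1)\beta$. It is finite by (2), and the claim follows by induction on its height.

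So $R$ rounds of peeling recover all the marks at the root of $\mathbb S$, with probability tending to one as $R\to\infty$. Here we take $K$ to be the set of surviving lines and $\xi$ to be their degree sequence. Let $R\to\infty$ slowly. We obtain a rule, depending only on $G$, that with high probability recovers the marks at all but $o(N)$ points.

Given $G$, encode $(\xi,K,f)$ as an integer vector with $O(N)$ coordinates: the values $\xi_v$, the multiplicities in $K$ of the lines of $G$, and the indicators of $f(v)=e$ for $v\in e\in G$. The degrees and values have bounded second moments. So with high probability this vector is within $\ell^1$-distance $o(N)$ of the vector produced by the rule. A ball of that radius contains $e^{o(N)}$ integer vectors.

Call an outcome *good* if it satisfies (7), the conclusions of Steps 2–4, and $\sum_v\xi_v=cN+o(N)$. Fix the error terms so that the outcome is good with probability at least $1/2$. Let $\mathcal G$ consist of the sets $G$ arising from good outcomes. Each $G\in\mathcal G$ arises from at most $e^{o(N)}$ good triples $(\xi,K,f)$.

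**Step 5: the probability of one triple.** The probability of given $\xi$ and $f$ is
$$\frac{c^{\sum\xi_v}}{(e^c-1)^N\prod_v\xi_v!}\Big(\frac cD\Big)^{|Z|}.$$
By memorylessness, each accepted lift is uniform among the available ones. So by (7), a given good sequence of $m$ lifts has conditional probability at most
$$e^{o(N)}(Mc^k)^{-m}\prod_{i<m}(1-i/m_0)^{-k}\le(Mc^k)^{-m}e^{cN+o(N)}.$$
At most $m!\prod_v\xi_v!$ sequences give the same multiset $K$. Also,
$$\sum_v\xi_v=km+o(N),\qquad m!\,M^{-m}=(c/D)^me^{-cN/k+o(N)}.$$
Multiplying, the probability of a good outcome with a given triple $(\xi,K,f)$ is at most
$$(1-e^{-c})^{-N}(c/D)^{m+|Z|}e^{-cN/k+o(N)}\le(1-e^{-c})^{-N}e^{o(N)}\,\mathbb P(Y_c=G).$$
The last step uses (1) and $|G|\le m+|Z|$. Summing over triples and using Step 4,
$$\tfrac12\le(1-e^{-c})^{-N}e^{o(N)}\,\mathbb P(Y_c\in\mathcal G).\qquad∎$$

## 5. Proofs of Theorems 1 and 2

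Fix $c\ge a$ and take $\mathcal G$ from Proposition 9. By Proposition 6, with $\varepsilon\to0$ slowly, we may discard a negligible part of $\mathcal G$ and assume that $\operatorname{rk}G=N-o(N)$ for all $G\in\mathcal G$.

Let $\mathcal S$ be the family of all completions $G\cup J$ as in Lemma 8, with $G\in\mathcal G$. By that lemma and (1), the completions of $G$ have total probability at least $e^{-o(N)}\mathbb P(Y_c=G)$. Each member of $\mathcal S$ has size $O(N)$, so it arises from at most $e^{o(N)}$ sets $G$. Hence
$$\mathbb P(Y_c\in\mathcal S)\ge(1-e^{-c})^Ne^{-o(N)}.\tag{8}$$

**Part (a).** Take $c=a$. By (2), the members of $\mathcal S$ have size $r+o(N)$. Let $\mathcal B_0$ be the set of bases contained in a member of $\mathcal S$. Then
$$\mathbb P(Y_a\in\mathcal S)\le\sum_{B\in\mathcal B_0}\mathbb P(Y_a=B)\sum_{\ell\le o(N)}\frac1{\ell!}\Big(\frac{Mp}{1-p}\Big)^\ell=|\mathcal B_0|\Big(\frac aD\Big)^Ne^{-aN/k+o(N)},$$
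where we used $D^{N-r}=e^{o(N)}$. With (8), this gives
$$|\mathcal B_0|\ge(\gamma D)^Ne^{-o(N)}.$$
By (4), the total number of bases is at most $(\gamma DN/r)^r=(\gamma D)^Ne^{o(N)}$. This proves (a). Applied to the boundary matrix of the simplex, it also completes the proof of Theorem 1.

**Part (b).** We use the concentration inequality of Cryan, Guo and Mousa [CGM]. Let $B$ be a uniform basis of a matroid of rank $r$, and let $\psi$ change by at most $1$ under a single basis exchange. Then, for an absolute constant $\kappa>0$,
$$\mathbb P\big(|\psi(B)-\mathbb E\psi|\ge s\big)\le2e^{-\kappa s^2/r}.$$

Take $\psi(B)=\min_{B'\in\mathcal B_0}|B\setminus B'|$. We have just shown that $\mathbb P(\psi=0)\ge e^{-o(N)}$, which forces $\mathbb E\psi=o(N)$. So with high probability $B$ differs in $o(N)$ lines from some $G\in\mathcal G$.

Such a change preserves the local limit. Let $U$ be the set of points on the changed lines, so $|U|=o(N)$. The radius-$R$ ball at $v$ is unchanged unless $v$ is within distance $R$ of $U$ in $G$. Among points whose radius-$2R$ ball in $G$ has size at most $b$, at most $b|U|$ are that close to $U$. The proportion of the remaining points is small for large $b$, because $G$ converges locally. This proves (b).

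**Part (c).** For $c\ge a$, combine (3) and (8). For $c<a$, the lower bound follows from (a) and (1), by counting bases only. For the upper bound, every set $S$ of full rank has $|S|\ge r$, so
$$\mathbb P(Y_c=S)\le(c/a)^Ne^{(a-c)N/k+o(N)}\,\mathbb P(Y_a=S).$$
Summing over $S$ and applying (3) gives the bound $(\gamma ce^{-c/k})^Ne^{o(N)}$. ∎

## 6. Proof of Theorem 3

We show that there are few possibilities for the last faces removed in a collapse, and then apply (4). The division into heavy and light vertices is in the spirit of [ALLM]. Call the $(d-1)$-faces *ridges*.

Let $C$ be the constant in (4), and define $\eta$ by $C\eta e^{eC+1}=1/2$. Choose $\delta>0$, and then $\varepsilon\in(0,1/(2\,d!))$, so small that
$$2d\,\delta^{1/(d-1)}+4d^2\varepsilon/\delta^2\le\eta.$$
Put $m=\lfloor\varepsilon n^d\rfloor$ and $r_0=N-r=\binom{n-1}{d-1}$. For large $n$ we have $r_0\le m\le r$.

Fix a collapse of $T\in\mathcal C_{n,d}$, and let $R_0$ be the set of the $r_0$ surviving ridges. List the removed pairs in reverse order as $(\tau_1,\sigma_1),(\tau_2,\sigma_2),\dots$, where $\tau_i$ is a ridge of $\sigma_i$. All ridges of $\sigma_i$ other than $\tau_i$ lie in $R_0\cup\{\tau_1,\dots,\tau_{i-1}\}$. Put
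$$F=\{\sigma_1,\dots,\sigma_m\},\qquad R=R_0\cup\{\tau_1,\dots,\tau_m\},$$
so that $|R|\le2m$.

Let $\ell_w$ be the number of members of $R$ containing the vertex $w$. Call $w$ *heavy* if $\ell_w>\delta n^{d-1}$, and *light* otherwise. The set $X$ of heavy vertices has size at most $2dm/(\delta n^{d-1})$. There are $e^{o(n^d)}$ possible pairs $(R_0,X)$. We fix one and count the possible sets $F$.

**Encoding $F$.** Start with $R'=R_0$. While some untested $d$-simplex $\sigma$ has exactly one ridge $\tau$ outside $R'$, take the first such simplex in a fixed order and *test* whether it lies in $F$. If it does, add $\tau$ to $R'$.

By induction, a successful test of $\sigma_i$ adds exactly $\tau_i$, because $\tau_i$ cannot have been added earlier. The procedure finds all of $F$, since otherwise the first unfound $\sigma_i$ could still be tested.

The *apex* of a test is the vertex $\sigma\setminus\tau$. Call the test *cheap* if its apex is light or $\sigma$ has two heavy vertices. Otherwise call it *expensive*. The kind of each test is determined by $X$ and the current state. So $F$ is determined by two binary strings: the answers to the cheap tests and the answers to the expensive tests.

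**There are at most $\eta nm$ cheap tests.** If the apex is $w$, then adding $w$ to any $(d-1)$-subset of $\tau$ gives a member of $R$. Write sets as increasing tuples. The Loomis–Whitney inequality then shows that there are at most $\ell_w^{d/(d-1)}$ such sets $\tau$. Summing over light $w$ gives at most $2d\,\delta^{1/(d-1)}nm$ tests. The number of simplices with two heavy vertices is at most $|X|^2n^{d-1}\le4d^2\varepsilon\delta^{-2}nm$.

**If $j$ cheap tests succeed, there are at most $(j+r_0)n$ expensive tests.** A successful expensive test adds a ridge disjoint from $X$. So at most $j+r_0$ members of $R$ meet $X$. The simplex in an expensive test contains one of these members, namely any of its ridges through the apex.

Pad the two strings with zeros to these lengths. By (4), each $F$ lies in at most $(\gamma n)^r(C/n)^m$ hypertrees. Therefore
$$\begin{aligned}
\frac{|\mathcal C_{n,d}|}{(\gamma n)^r}&\le e^{o(n^d)}\Big(\frac Cn\Big)^m\sum_{j=0}^m\binom{\lfloor\eta nm\rfloor}{j}\binom{(j+r_0)n}{m-j}\\
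&\le e^{o(n^d)}\sum_{j=0}^m\frac{(C\eta m)^j}{j!}\cdot\frac{(C(j+r_0))^{m-j}}{(m-j)!}.
\end{aligned}$$
Apply $x^i/i!\le e^{ex-i}$ to the last factor. Since $r_0=o(n^d)$, the right side is at most
$$e^{-m+o(n^d)}\sum_{j\ge0}\frac{(C\eta e^{eC+1}m)^j}{j!}=e^{-m/2+o(n^d)}.$$
Theorem 1 now gives Theorem 3. ∎

## 7. Proof of Theorem 4

We have $\dim H_d(Y;\mathbb F)=|Y|-\operatorname{rk}_{\mathbb F}Y$, where $|Y|$ counts $d$-faces. The number $\nu(Y)$ does not depend on the field. So Proposition 6, applied over $\mathbb F$ and over $\mathbb Q$, proves the first assertion.

For the second, we pass from small Betti numbers to the threshold by a sprinkling argument, as in [LP1]. Let $c<c'<c_d^*$ and put $b(p)=\mathbb E\dim H_d(Y_d(n,p);\mathbb F)$. By [LP1], the rational top Betti number of $Y_d(n,c'/n)$ is $o(n^d)$ with high probability. The first assertion and the uniform integrability of $|Y|/n^d$ then give $b(c'/n)=o(n^d)$.

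Let $\lambda(p)$ be the expected number of $d$-faces that lie in the support of some $\mathbb F$-cycle. This function is increasing. Deleting a face lowers $\dim H_d$ exactly when the face lies in such a support, so Russo's formula gives $p\,b'(p)=\lambda(p)$. Hence
$$\lambda(c/n)\log(c'/c)\le b(c'/n)=o(n^d).$$
With high probability, therefore, every $\mathbb F$-cycle of $Y_d(n,c/n)$ has $o(n^d)$ faces.

A *core* is a nonempty pure $d$-complex in which every ridge lies in at least two $d$-faces. By [ALLM, Theorem 4.1], there is $\delta>0$ such that, with high probability, every minimal core in $Y_d(n,c/n)$ with at most $\delta n^d$ faces contains the boundary of a $(d+1)$-simplex. The support of a nonzero cycle is a core. So every cycle of minimal support contains such a boundary, and by minimality is supported on it. Cycles of minimal support span $H_d$. ∎

## 8. Remarks on torsion

Theorem 1 and Kalai's formula determine the mean square torsion of a uniform $T\in\mathcal T_{n,d}$:
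$$\mathbb E\,|H_{d-1}(T;\mathbb Z)|^2=\gamma_{d+1}^{-(1+o(1))\binom nd}.$$

The uniform law on $\mathcal T_{n,d}$ is at most $e^{O(n^d)}$ times the law of $Y_d(n,1/n)$. So is the determinantal law, by Kalai's bound $|H_{d-1}(T;\mathbb Z)|^2\le(d+1)^r$. For each prime $p$, Proposition 6 therefore gives $\dim H_{d-1}(T;\mathbb F_p)=o(n^d)$ with high probability under both laws. This was known for the determinantal law when $d=2$ [M3].

Our results do not determine the typical order of $H_{d-1}(T;\mathbb Z)$ under the uniform law.
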